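\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=2.5cm]{geometry}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\BS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\W}{\bigwedge\nolimits}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hgt}{\operatorname{ht}}
\numberwithin{equation}{section}
\newtheorem*{thm1}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

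\title{The vanishing range of Veronese syzygy functors\\ in large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

Each row of the Betti table of a Veronese embedding of $\P(V)$ is a sequence of polynomial functors of $V$. Ein and Lazarsfeld conjectured exactly where this sequence becomes nonzero. We prove their formula for every row once the degree is large, with a bound on the degree that does not depend on $\dim V$. The proof rests on a constraint on the Schur functors that can occur near the beginning of a row.

To state the results, let $V$ be a complex vector space, and let $K_{p,q}(V,b;d)$ be the cohomology of
$$\W^{p+1}\Sym^dV\otimes\Sym^{(q-1)d+b}V\to\W^{p}\Sym^dV\otimes\Sym^{qd+b}V\to\W^{p-1}\Sym^dV\otimes\Sym^{(q+1)d+b}V.$$
These are the $p$-th syzygies of weight $q$ of $\O_{\P(V)}(b)$ under the $d$-th Veronese embedding. Following Fulger and Zhou \cite{FZ}, we write $\BK_{p,q}(b;d)$ for the resulting functor of $V$. They studied its Schur decomposition mainly for fixed $p$ and growing $d$, where only $q\leq1$ contributes. For $q\geq2$ the first question is for which $p$ the functor is nonzero at all. Ein and Lazarsfeld \cite{EL}, and then Ein, Erman and Lazarsfeld \cite{EEL}, constructed nonzero classes in an explicit range of $p$, and conjectured that the range is optimal. Its lower end does not involve $\dim V$. For $q=2$ and $b=0$ it is the value $3d-2$ predicted by Ottaviani and Paoletti \cite{OP}.

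The closest vanishing results in the literature are of three kinds:
\begin{enumerate}[a)]
\item Bounds that hold for all $V$ but are linear in $d$. Green \cite{G2} gives $\BK_{p,q}(b;d)=0$ for $p\leq(q-1)d+b$. Bruns, Conca and R\"omer \cite{BCR} improve this to $p\leq d+1$ when $q=2$ and $b=0$.
\item Bounds of the conjectured order $d^{q-1}$ that deteriorate with the dimension. On $\P^n$, Park \cite{P} proves vanishing for $p$ up to about $d^{q-1}/n!$.
\item Sharp bounds in special cases. These include $\dim V=q+1$ (\cite[Rem.~6.5]{EL}), the case $d=2$ (\cite{JPW}), and the case $q=2$, $b=0$ with $d=3$ or $4$ (Vu, \cite{V1}, \cite{V2}).
\end{enumerate}
Our main result (see Theorem \ref{main}) is sharp, applies to every row, and holds in all dimensions at once.

\begin{thm1}
Fix $q\geq1$ and $b\geq0$. There is $d_0=d_0(q,b)$ such that, for all $d\geq d_0$,
$$\BK_{p,q}(b;d)\neq0\quad\Longleftrightarrow\quad p\ \geq\ \binom{d+q}{q}-\binom{d-b-1}{q}-q.$$
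\end{thm1}

The theorem determines the lowest nonzero rational homology group in the corresponding families of hypergraph matching complexes. It also gives a vanishing theorem on all projective schemes, with a bound on $d$ that does not depend on the scheme (Corollary \ref{consequences}). We do not prove the conjecture for small $d$, and we do not treat the upper end of the range for a fixed $V$.

The main difficulty is the uniformity in $V$. The Schur functors to be excluded could have on the order of $d^{q-1}$ rows, so they cannot be reached by fixing $V$ and letting $d$ grow. We control them through their first row (see Theorem \ref{firstrow}).

\begin{thm1}
Fix $q\geq2$, $b\geq0$, $C>0$ and $\epsilon>0$. If $d$ is large and $p\leq Cd^{q-1}$, then every Schur functor $\BS_\lambda$ in $\BK_{p,q}(b;d)$ has $\lambda_1>d^{q-\epsilon}$.
\end{thm1}

\noindent These partitions have only $O(d^q)$ boxes, so the exponent is optimal.

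\vskip.5cm
The main theorem is proved by an induction that lowers $d$. We filter a syzygy by the number of its wedge factors that are not divisible by a general linear form. We would like to split its leading term into a syzygy in degree $d-1$ and a syzygy of weight $q-1$ on a hyperplane. An obstruction to the splitting would be a representation with a short first row, and Theorem \ref{firstrow} rules this out. The recursion so obtained gives the conjectured value up to a constant. A determinantal relation then reduces the constant to the known case $\dim V=q+1$.

The bound on first rows has an analytic source. When $\dim V$ is large compared with $d$, one cannot arrange that most factors of a tensor in $(\Sym^dV)^{\otimes k}$ share a linear factor. One can arrange that they share a factor of degree about $\log k$, and we construct it at random. We then restrict to its zero locus, which removes almost all the factors and lowers the cohomological degree by one.

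Section 2 constructs the common factor. Section 3 uses it to bound the regularity of tensor products of kernel bundles, independently of $V$. Section 4 proves the bound on first rows, and Section 5 proves the main theorem.

\section{Notation and facts}

\paragraph{1.} We work over $\C$ and abbreviate $\Sym^d$ to $S^d$. \emph{All implied constants, and all conditions $d\gg0$, are independent of $V$.} If $U$ is a polynomial representation, then every $\BS_\nu V$ in $\BS_\lambda V\otimes U$ has $\nu\supseteq\lambda$. In $\Sym(V\otimes\C^k)=(\Sym V)^{\otimes k}$, the ideal of $j\times j$ minors is the sum of the $GL(V)$-isotypic components with at least $j$ rows (\cite{DEP}).

\paragraph{2.} Let $\P=\P(V)$, with $H^0(\O(1))=V$ and $\dim V\geq2$. The bundle
$$M_d=\ker(S^dV\otimes\O\to\O(d))$$
is $1$-regular. A \emph{product} is a bundle $F=\bigotimes_{l\in I}M_{d_l}$. Its \emph{length} is $|I|$, and its \emph{degrees} are the $d_l$. For $T\subseteq I$ we put $F_T=\bigotimes_{l\in T}M_{d_l}$. Tensoring the defining sequences shows that $H^i(F(t))$ is a polynomial representation for $t\geq-1$. Taking their exterior powers gives, for $q\geq1$ and $b\geq-1$,
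\begin{equation}\label{koszul}
K_{p,q}(V,b;d)=H^q(\W^{p+q}M_d(b)).
\end{equation}
For $q\geq2$ this also equals $H^{q-1}(\W^{p+q-1}M_d(b+d))$. Exterior and symmetric powers of $M_d$ are direct summands of products.

\paragraph{3.} For $b\geq0$ and $d\geq b+q+2$, put
$$h_{q,b}(d)=\binom{d+q}{q}-\binom{d-b-1}{q}=\sum_{i=0}^{b+q}\dim S^{d-i}\C^q.$$
Then $h_{0,b}=0$ and $h_{1,b}=b+2$. For $q\geq1$,
\begin{equation}\label{pascal}
h_{q,b}(d)-h_{q,b}(d-1)=h_{q-1,b+1}(d),\qquad h_{q,b}(d)\sim\frac{b+q+1}{(q-1)!}\,d^{q-1}.
\end{equation}
We use two known results, both for $q\geq1$.
\begin{enumerate}[i)]
\item If $p+q\geq h_{q,b}(d)$, then $K_{p,q}(V,b;d)\neq0$ once $\dim V$ is large (\cite[Thm.~2.1]{EEL}).
\item If $p+q<h_{q,b}(d)$, then $K_{p,q}(\C^{q+1},b;d)=0$. This follows from Serre duality and Green's vanishing theorem (\cite[Thm.~3.a.1]{G1}, \cite[Rem.~6.5]{EL}).
\end{enumerate}

\paragraph{4.} For a vector bundle $F$ and $r\geq1$, let $\reg^rF$ be the least integer $e\geq0$ such that
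$$H^i(F(t))=0\quad\mbox{whenever }i\geq r\mbox{ and }t+i\geq e.$$
Let $\cR(e)$ be the smallest class of objects of $D^b(\P)$ that is closed under extensions and direct summands, and contains $\O(t)[i]$ for all $i\geq0$ and $t+i\geq-e$. It contains the $e$-regular sheaves, since they have finite linear resolutions. We have $\cR(e)\otimes\cR(e')\subseteq\cR(e+e')$ for the derived tensor product. If $\cG\in\cR(e)$, then
\begin{equation}\label{twist}
H^i(F\otimes\cG(t))=0\quad\mbox{for }i\geq r\mbox{ and }t+i\geq\reg^rF+e.
\end{equation}
In particular, a product of length $k$ has $\reg^1\leq k$. For $r\geq2$, the defining sequence of $M_d$ gives
\begin{equation}\label{peel}
\reg^r(F\otimes M_d)\leq\max\{\reg^rF,\ \reg^{r-1}F-d+1\}\leq\reg^{r-1}F.
\end{equation}

\paragraph{5.} Fix a Hermitian metric on $V$. For unit vectors put $\dist(x,y)=\sqrt{1-|\langle x,y\rangle|^2}$. This is a metric on the set of lines. For $f\in S^mV$, let $\|f\|$ be the infimum of $\sum|c_i|$ over all expressions $f=\sum c_iv_{i1}\cdots v_{im}$ with unit vectors $v_{ij}$. This norm is submultiplicative.

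By Banach's theorem (\cite{Ba}, \cite[Ch.~1]{Di}), a symmetric multilinear form on a Hermitian space attains its norm on the diagonal. Thus the unit ball of $S^mV$ is the absolutely convex hull of the powers $x^m$ of unit vectors. In particular, a multilinear form on $S^mV\times\cdots\times S^mV$ attains its norm at a tuple of such powers.

Given a unit vector $x$, write $f\in S^jV$ as $\sum x^{j-i}P_i$ with $P_i\in S^i(x^\perp)$. Put $|f|_{x,\rho}=\sum\rho^i\|P_i\|$, with the norms taken in $x^\perp$. This is also submultiplicative, and $|y|_{x,\rho}\leq|\langle y,x\rangle|+\rho$ for a unit vector $y$. We claim that
\begin{equation}\label{local}
\|x^{m-j}f\|\leq|f|_{x,\rho}\qquad\mbox{if }j\leq m\mbox{ and }\rho\geq\sqrt{3j/m}.
\end{equation}
It is enough to bound $\|x^{m-i}w^i\|$ for a unit vector $w\perp x$ and $i\geq1$. Cauchy's estimate for $(x+zw)^m$ on the circle $|z|^2=i/m$ gives $\binom mi\|x^{m-i}w^i\|\leq(3m/i)^{i/2}$. Since $\binom mi\geq(m/i)^i$, we get $\|x^{m-i}w^i\|\leq(3i/m)^{i/2}$.

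\paragraph{6.} We use the Lov\'asz local lemma in the following form. Let $B_i$ be finitely many events, each determined by a nonempty subset of a family of independent random variables. For any such event $E$, let $\sigma(E)$ be the sum of $\Pr(B_i)$ over the $B_i$ that share a variable with $E$. If $\sigma(B_i)\leq1/4$ for all $i$, then the event $\Omega$ that no $B_i$ occurs has positive probability. Moreover $\Pr(E\mid\Omega)\leq2\Pr(E)$ whenever $\sigma(E)\leq1/4$. This is the conditional local lemma of \cite{HSS}, with weights $2\Pr(B_i)$.

\section{Common factors in $\bigotimes^kS^m$}

In this section we show that any $k$ powers of linear forms can be perturbed very slightly so that almost all of them acquire a common factor of small degree.

\begin{rmk}
Several tools in this paper come from elsewhere:
\begin{itemize}
\item Exponential random weights are used to decompose metric spaces in \cite{MPX}. The ball-growing argument in Section 4 goes back to \cite{Aw}.
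\item Partial regularities of tensor products are studied in \cite{ES}.
\item The induction along a general hyperplane is modelled on Green's proof of Macaulay's theorem \cite{G3}. The inclusion $M_{d-1}\subset M_d$ is applied to Veronese syzygies in \cite{Ke}.
\item Determinantal Koszul cycles appear in \cite{BCR}. A content computation close to the one in Lemma \ref{rows} bounds the number of rows in \cite[Lem.~3.2]{V2}.
\end{itemize}
\end{rmk}

\begin{lem}\label{divide}
There is an absolute constant $C_0$ with the following property. Let $x_1,\ldots,x_k\in V$ be unit vectors, let $R\geq\max\{k,m,2\}$, and let $a\geq C_0\log R$ be an integer. Put $\delta=2000a^4/m$. There are independent random variables $X_1,\ldots,X_k$ that determine a nonzero form $g\in S^aV$ and a set of \emph{bad} indices, such that:
\begin{enumerate}[i)]
\item If $l$ is not bad, then $x_l^m$ is within $R^{-2}$ of a multiple of $g$.
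\item Each $l$ is bad with probability at most $\delta$.
\item Whether $l$ is bad depends only on the $X_i$ with $\dist(x_i,x_l)\leq1/20$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $\delta<1$. Put $\rho=\sqrt{3a^2/m}$, so that $a^2\leq m$ and $1/R\leq\rho a\leq1$. Let $X_i=(\gamma_i,E_i)$, where $\gamma_i$ is uniform in the unit disc and $E_i$ is an independent exponential variable of mean $1$. Put $t_i=E_i^{-2}$ if $R^{-2}\leq E_i\leq R^2$. Otherwise put $t_i=1$, and say that $i$ is \emph{clipped}. Define
$$g=\sum_i\gamma_it_ix_i^a.$$
This is nonzero almost surely.

Fix $l$, and write $x=x_l$ and $c_i=\langle x_i,x\rangle$. Call $i$ \emph{near} if $\dist(x_i,x)\leq1/20$. Put
$$S=\sum_{i\text{ near}}t_i|c_i|^a,\qquad g_0=\sum_{i\text{ near}}\gamma_it_ic_i^a.$$
Since $l$ is near, $S\geq R^{-4}$. Declare $l$ bad if some near index is clipped, or if $|g_0|<9\rho aS$. Then iii) holds.

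For i), put $\tau=\sqrt{1-1/400}$. We have $|x_i^a|_{x,1/a}\leq3\max\{|c_i|,\tau\}^a$. If $C_0$ is large, the indices that are not near contribute at most $3R^5\tau^a\leq S/R$ to $|g|_{x,1/a}$. Hence $|g|_{x,1/a}\leq4S$. If $l$ is not bad, the coefficient $c$ of $x^a$ in $g$ satisfies $|c|\geq8\rho aS$. Write $g=c(x^a-u)$. Since $u$ has no $x^a$ term,
$$|u|_{x,\rho}\leq\rho a\,|u|_{x,1/a}\leq1/2.$$
The form $x^m-x^{m-a^2}u^a$ is a multiple of $g$. By \eqref{local}, it is within $2^{-a}\leq R^{-2}$ of $x^m$.

For ii), the probability that some index is clipped is at most $2/R$. Let $S_{\max}$ be the largest term of $S$. Varying only the $\gamma_i$ that belongs to this term shows that, given all the $E_i$, the inequality $|g_0|<9\rho aS$ has probability at most $(9\rho aS/S_{\max})^2$. So it suffices to prove that $\mathbf E(S/S_{\max})^2\leq6$ when all $t_i$ are replaced by $E_i^{-2}$.

The terms of $S$ are then $Y_i^{-2}$, where the $Y_i$ are independent exponential variables of rates $r_i=|c_i|^{a/2}$. Condition on their minimum $y$ and on the index that attains it. The other $Y_i-y$ are again independent exponential variables of rates $r_i$, and
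$$\mathbf E(y/Y_i)^2\leq r_i\int_0^\infty\frac{y^2}{(y+s)^2}\,ds=r_iy.$$
Thus $S/S_{\max}-1$ is a sum of independent variables in $[0,1]$, with mean at most $z=y\sum r_i$. Hence the conditional second moment of $S/S_{\max}$ is at most $1+3z+z^2$. Finally $z$ is exponential of mean $1$, so this has expectation $6$.
\end{proof}

\begin{cor}\label{span}
Let $k,m,R,a,\delta$ be as above, and give the indices $1,\ldots,k$ nonnegative weights. Then $(S^mV)^{\otimes k}$ is spanned by tensors $f_1\otimes\cdots\otimes f_k$ of the following kind: outside a set $T$ carrying at most the fraction $\delta$ of the total weight, the $f_l$ have a common factor of degree $a$.
\end{cor}

\begin{proof}
Let $\Phi$ be a multilinear form of norm $1$, attained at $(x_1^m,\ldots,x_k^m)$. In Lemma \ref{divide}, choose an outcome whose bad set $T$ has at most the expected weight. Replace $x_l^m$, for $l\notin T$, by the nearby multiple of $g$. The value of $\Phi$ changes by at most $(1+R^{-2})^k-1<1$, so it remains nonzero.
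\end{proof}

\section{Asymptotic regularity of $\bigotimes M_{d_l}$}

We now show that, up to logarithms, products have the partial regularities that the Ein--Lazarsfeld conjecture suggests.

\begin{thm}\label{regthm}
Fix $r\geq1$ and $C>0$. There is a constant $B$ such that, for $d\gg0$, every product $F$ of length $k\leq d^C$ with degrees at least $d$ satisfies:
\begin{enumerate}[i)]
\item $\reg^rF\leq(\log d)^B(1+k/d^{r-1})$.
\item $\reg^{r+1}F=0$, provided that $k\leq d^r/(\log d)^{B+1}$.
\end{enumerate}
\end{thm}

\subsection{Multiplication maps}

\begin{lem}\label{generate}
Let $F$ be a vector bundle, and let $i\geq1$, $t+i\geq0$ and $d\geq3$.
\begin{enumerate}[i)]
\item If $V\otimes H^i(F\otimes M_{d-1}(t))\to H^i(F\otimes M_d(t))$ is not surjective, then $\reg^{i+1}F\geq t+i$ and $\reg^iF\geq t+i+2$.
\item If $V\otimes H^i(F(t-1))\to H^i(F(t))$ is not surjective, then $\reg^{i+1}F\geq t+i$.
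\end{enumerate}
\end{lem}

\begin{proof}
Let $K$ be the kernel of the surjection $V\otimes M_{d-1}\to M_d$. In i) we have $H^{i+1}(F\otimes K(t))\neq0$. The space $H^0(M_d(1))$ is spanned by the elements $xf\otimes y-yf\otimes x$, with $x,y\in V$ and $f$ a monomial. These come from $V\otimes H^0(M_{d-1}(1))$. Hence $K$ is $2$-regular, and \eqref{twist} gives the first inequality.

The snake lemma gives
$$0\to K\to\BS_{(d-1,1)}V\otimes\O\to M_1(d-1)\to0.$$
So $H^{i+1}(F(t))\neq0$ or $H^i(F\otimes M_1(t+d-1))\neq0$. Either one implies the second inequality.

In ii) we have $H^{i+1}(F\otimes M_1(t-1))\neq0$, and \eqref{twist} applies.
\end{proof}

Next we describe the effect of a common factor. Let $g\neq0$ have degree $a\leq d$, and let $D$ be its divisor. The trivial bundle $gS^{d-a}V\otimes\O_D$ lies in $M_d|_D$. It is a direct summand there, because it is one in $S^dV\otimes\O_D$. Let $\overline M_d$ be the quotient, and let $\widetilde M_d=\ker(M_d\to\overline M_d)$. Locally we can write $M_d=M'\oplus M''$ with $\widetilde M_d=M'\oplus gM''$.

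Given $F_A=\bigotimes_{l\in A}M_{d_l}$ and $N\geq1$, put
\begin{equation}\label{polar}
\cP=\mbox{the image of }\Big(\bigotimes\nolimits_{l\in A}\widetilde M_{d_l}\Big)(ND)\mbox{ in }F_A(ND)/F_A.
\end{equation}
Filter $\cP$ by the order $s$ of the pole along $D$. The local description shows that $\cP$ is an iterated extension of sheaves
\begin{equation}\label{pieces}
\O_D(sD)\otimes\bigotimes\nolimits_{l\in J}\overline M_{d_l},\qquad 1\leq s\leq N,\quad J\subseteq A,\quad|J|\leq N-s.
\end{equation}
Each of these is a summand of $F_J\otimes\O_D(sa)$, and $\O_D\in\cR(a-1)$. Therefore $\cP\in\cR(N-2)$.

Say that a map of vector bundles $u:E^-\to E$ is \emph{$(r,e)$-null} if it induces zero on $H^r(\,\cdot\otimes\cG(e-r))$ for every $\cG\in\cR(0)$. It then kills $H^i(E^-(t))$ for all $i\geq r$ and $t+i\geq e$. A map that factors through a bundle with $\reg^r\leq e$ is $(r,e)$-null.

\begin{lem}\label{cut}
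Let $v:F_A^-\to F_A$ be a map of products, given on each factor by a form divisible by $g$. Let $r\geq2$ and $N\geq1$, and let $u:E^-\to E$ be $(r-1,\,e-N+1)$-null. If $\reg^r(F_A^-\otimes E^-)\leq e+Na$, then $v\otimes u$ is $(r,e)$-null.
\end{lem}

\begin{proof}
By \eqref{twist}, the group $H^r(F_A^-(ND)\otimes E^-\otimes\cG(e-r))$ is zero. So every class in $H^r(F_A^-\otimes E^-\otimes\cG(e-r))$ is the boundary of a class in
$$H^{r-1}\big((F_A^-(ND)/F_A^-)\otimes E^-\otimes\cG(e-r)\big).$$
The image of $v$ lies in $\bigotimes\widetilde M_{d_l}$. Hence $v$ carries the latter class through $H^{r-1}(\cP\otimes E^-\otimes\cG(e-r))$. Since $\cP(N-2)\otimes\cG\in\cR(0)$, this group is killed by $u$.
\end{proof}

The two lemmas combine into the following alternative.

\begin{lem}\label{alternative}
Let $F$ be a product indexed by $I$, let $r\geq2$, and suppose that $e=\reg^rF\geq1$. Let $G\subseteq I$ be a weighted set of factors of degrees at least $m+2$. Let $\delta$ be given by Corollary \ref{span} for $(S^mV)^{\otimes G}$, with $a\geq2$. Then one of the following holds:
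\begin{enumerate}[a)]
\item Deleting one factor and lowering the degrees in $G$ by at most $m$ gives a product $F'$ with $\reg^{r+1}F'\geq e-1$ and $\reg^rF'\geq e+1$.
\item Lowering all degrees in $G$ by $m$ gives a product $F^-$ with $\reg^rF^-\geq2e$.
\item Deleting from $G$ all but at most the fraction $\delta$ of its weight gives a product $F'$ with $\reg^{r-1}F'\geq e/2$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $i\geq r$ and $t$ with $t+i=e-1$ and $H^i(F(t))\neq0$. Suppose that a), b) and c) all fail. By Lemma \ref{generate}.i), applied one degree at a time, $(S^mV)^{\otimes G}\otimes H^i(F^-(t))\to H^i(F(t))$ is surjective.

Take one of the spanning tensors of Corollary \ref{span}, with exceptional set $T$. Put $A=G\setminus T$ and $N=\lceil e/2\rceil$. Since c) fails, $\reg^{r-1}F_{I\setminus A}\leq e-N$. Since b) fails, $\reg^rF^-\leq e-1+Na$. By Lemma \ref{cut}, multiplication by the tensor is $(r,e-1)$-null. Hence $H^i(F(t))=0$, a contradiction.
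\end{proof}

\subsection{Proof of Theorem \ref{regthm}}

Put $R=d^{C+1}$, and use Corollary \ref{span} with $a=O(\log d)$.

\paragraph{High cohomology.} We first show that $\reg^QF=0$ for some $Q=O(\log d)$. Take $m=\lceil(\log d)^5\rceil$, so that $\delta\leq1/4$. For a product $E=\bigotimes_{l\in I}M_{d_l}$, define
$$\hgt(E)=\max\{2j+\log_2\reg^jE\ :\ \reg^jE\geq1\},$$
with value $0$ if the set is empty. Define also
$$\Psi(E)=\sum_l\varphi(d_l)+4\log_2(1+|I|),\qquad\varphi(x)=R^{-1}(1.1)^{(d-x)/m}.$$
Consider the finitely many products whose length and degrees are at most the length and the largest degree of $F$. Let $E$ maximize $\hgt-\Psi$ among them. We claim that $\hgt(E)\leq2+\log_2R$.

Otherwise $\hgt(E)$ is attained at some $j\geq2$. By \eqref{peel}, deleting a factor lowers $\hgt$ by at most $2$. So every factor has $\varphi(d_l)\leq2$, and therefore $d_l\geq d-O(m\log R)\geq m+2$. Apply Lemma \ref{alternative} at the index $j$. Alternatives a) and b) raise $\hgt$ by at least $1$. (For a), use the first inequality if $e\geq2$, and the second if $e=1$.) Alternative c) lowers $\hgt$ by at most $3$. We choose $G$ as follows.
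\begin{itemize}
\item If $\sum\varphi(d_l)>5$, use the weights $\varphi(d_l)$, and choose $G$ of weight in $(5,7]$. Then a) and b) raise $\Psi$ by at most $0.7$, and c) lowers it by at least $15/4$.
\item If $\sum\varphi(d_l)\leq5$, use equal weights and $G=I$. Then a) and b) raise $\Psi$ by at most $0.5$, and c) lowers it by at least $4$.
\end{itemize}
In every case $\hgt-\Psi$ increases. This contradiction proves the claim. Hence $\hgt(F)\leq\Psi(F)+2+\log_2R=O(\log d)$, as required.

\paragraph{Part i).} We use induction on $r$. The case $r=1$ is in Fact 4. Let $r\geq2$, and choose $Q=O(\log d)$ as above, valid for degrees at least $d/2$. We may assume that $e_0=\reg^rF\geq2Q$.

Apply Lemma \ref{alternative} repeatedly, with $m=\lfloor d/(\log d)^2\rfloor$, with $G$ the set of all factors, and with equal weights. After a), pass to the new product and raise the index by one. After b), pass to the new product and keep the index. While the degrees remain at least $d/2$, alternative a) occurs at most $Q$ times, so the current regularity stays at least $e_0/2$. Each a) at worst halves it, each b) doubles it, and it never exceeds $k$. So c) occurs after $O(\log d)$ steps, before the degrees can fall to $d/2$.

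We obtain a product with $\reg^{r-1}\geq e_0/4$, with degrees at least $d/2$, and of length $O(k(\log d)^6/d)$. The induction hypothesis bounds $e_0$ as claimed.

\paragraph{Part ii).} By i), every subproduct of $F$ has $\reg^r\leq d-1$. Add the factors one at a time, and use \eqref{peel}.\qed

\section{First rows}

By Fact 2, the next statement contains the second theorem of the introduction.

\begin{thm}\label{firstrow}
Fix $r\geq1$, $C>0$ and $0<\epsilon<1/2$, and let $d\gg0$. Let $F$ be a product of length $k\leq Cd^r$ with degrees at least $d$, and let $t\geq d$. Then every $\BS_\lambda V$ in $H^r(F(t))$ has $\lambda_1>d^{r+1-\epsilon}$.
\end{thm}

\begin{proof}
Suppose that $\lambda_1\leq d^{r+1-\epsilon}$. Put $m=\lfloor d/2\rfloor$ and $L=\log d$. Let $F^-$ be obtained from $F$ by lowering all degrees by $m$. All the intermediate products have $\reg^{r+1}\leq L^{O(1)}$ by Theorem \ref{regthm}. So Lemma \ref{generate} shows that
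$$(S^mV)^{\otimes(k+1)}\otimes H^r(F^-(t-m))\to H^r(F(t))$$
is surjective. Here the copy of $S^mV$ with index $0$ multiplies the twist.

Compose with a projection onto $\BS_\lambda V$ and with a suitable linear form, and fix a suitable class in $H^r(F^-(t-m))$. We obtain a multilinear form $\Phi(f_0,\ldots,f_k)$ of norm $1$. Choose unit vectors with $|\Phi(x_0^m,\ldots,x_k^m)|=1$. We will perturb $\bigotimes x_l^m$ to a tensor that acts by zero on cohomology, while changing the value of $\Phi$ by $o(1)$.

\paragraph{The points are spread out.} Let $x$ be a unit vector. Since $H^r(F^-(t-m))$ is polynomial, a comparison of weights shows that $\Phi$ vanishes whenever $f_0\cdots f_k$ is divisible by $x^{\lambda_1+1}$.

Suppose that $\dist(x_l,x)\leq1/4$, and write $x_l=cx+w$ with $w\perp x$. By Cauchy's estimate for $(cx+zw)^m$ on $|z|=4$, the term of $x_l^m$ of degree $j$ in $w$ has norm at most $2^{m/2}4^{-j}$. So $x_l^m$ is within $2^{1-m/2}$ of a multiple of $x^{\lceil m/2\rceil}$. Making all these replacements keeps $\Phi$ nonzero. Therefore
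\begin{equation}\label{sparse}
\mbox{a ball of radius $1/4$ contains at most $2\lambda_1/m=O(d^{r-\epsilon})$ of the $x_l$.}
\end{equation}

\paragraph{Cells.} Put $\eta=d^{-\epsilon/8}$ and $J=\lfloor1/(40\eta)\rfloor$. Pick an unassigned index as a center, starting with $0$. Let $n_j$ be the number of unassigned indices within distance $j\eta$ of it. For some $j<J$ we have $n_{j+1}\leq(k+1)^{1/J}n_j$. Make the $n_j$ inner indices a \emph{cell}, discard the other $n_{j+1}-n_j$, and repeat.

This gives cells $P_0\ni0,P_1,\ldots$ of radius at most $1/40$, at mutual distances greater than $\eta$. The discarded set $Z$ has $|Z|=O(k\eta L)$.

\paragraph{Common factors.} Let $B$ be valid in Theorem \ref{regthm}.i) for all indices up to $r$, and for length at most $Cd^r$ and degrees at least $d/2$. For $1\leq s\leq r-1$, put
$$a_s=\lceil L^{B+2}\rceil(a_1\cdots a_{s-1})^4,\qquad\delta_s=2000a_s^4/m=L^{O(1)}/d.$$
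Apply Lemma \ref{divide} to $x_1,\ldots,x_k$ independently for each $s$, with $R=d^{r+1}$. This gives forms $g_s$ of degrees $a_s$. Let $T_s$ be the set of indices that are bad for all of $g_1,\ldots,g_s$, so that $T_0=\{1,\ldots,k\}$. Put $\Delta=\lceil d^{1-\epsilon/2}\rceil$. We claim that some outcome satisfies
\begin{equation}\label{outcome}
|T_s|=O(k\delta_1\cdots\delta_s),\qquad|T_{r-1}\cap Z|=o(d),\qquad|T_{r-1}\cap P_i|\leq\Delta\quad\mbox{for all }s,i.
\end{equation}

For $r=1$ this follows from \eqref{sparse}. For $r\geq2$, let $B_i$ be the event $|T_{r-1}\cap P_i|>\Delta$. By Markov's inequality, $\Pr(B_i)\leq\delta_1\cdots\delta_{r-1}|P_i|/\Delta$. Let $E$ be one of the $B_i$, or an event $l\in T_s$. By Lemma \ref{divide}.iii), the cells whose events share a variable with $E$ all lie in one ball of radius $1/40+1/10+1/20<1/4$. In the notation of Fact 6, \eqref{sparse} gives $\sigma(E)\leq d^{-\epsilon/2}L^{O(1)}$.

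So we can condition on no $B_i$ occurring, and this at most doubles the probability that $l\in T_s$. Markov's inequality, applied to the finitely many quantities $|T_s|$ and $|T_{r-1}\cap Z|$, gives \eqref{outcome}. Fix such an outcome. For $l\in T_{s-1}\setminus T_s$, replace $x_l^m$ by a multiple of $g_s$ within $R^{-2}$ of it.

\paragraph{Determinants.} Put $T'=T_{r-1}\setminus(Z\cup P_0)$. Partition $T'$ into $\Delta$ possibly empty sets $Y$, each meeting every cell at most once. Put $n=\lceil d^{\epsilon/3}\rceil$, so that $\Delta n\leq m$. In the ring $\bigotimes_{l\in T'\cup\{0\}}\Sym V$, define
$$D_Y=\sum_\sigma\operatorname{sgn}(\sigma)\bigotimes_{l\in Y\cup\{0\}}x_{\sigma(l)}^n,\qquad
w=\Big(x_0^{m-\Delta n}\otimes\bigotimes_{l\in T'}x_l^{m-n}\Big)\prod_YD_Y,$$
where $\sigma$ runs over the permutations of $Y\cup\{0\}$.

The identity permutations contribute $\bigotimes_{l\in T'\cup\{0\}}x_l^m$ to $w$. If an index $l\in T'$ is moved, then by \eqref{local} its factor has norm at most
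$$\theta=\big(\sqrt{1-\eta^2}+\sqrt{3n/m}\big)^n\leq\exp(-d^{\epsilon/12}/4).$$
All the other factors have norm at most $1$. The permutations are determined by their values on $T'$. So the remaining terms of $w$ have total norm at most $(1+k\theta)^k-1=o(1)$.

Replace $\bigotimes_{l\in T'\cup\{0\}}x_l^m$ by $w$, and keep $x_l^m$ for $l\in T_{r-1}\setminus T'$. All our replacements together change the value of $\Phi$ by $o(1)$.

\paragraph{The new tensor acts by zero.} Its part with indices in $T_s\cup\{0\}$ defines a multiplication map
$$u_s:F^-_{T_s}(-m)\to F_{T_s}.$$
For each $l\in T'$, the polynomial $w$ vanishes when the points with indices $0$ and $l$ coincide. Thus $w$ is a section of $M_m^{\otimes T'}(m)$. Multiplication by $w$ therefore factors through $\bigotimes_{l\in T'}S^{d_l-m}V\otimes\O(-m)$. Since $|T_{r-1}\setminus T'|=o(d)$, the map $u_{r-1}$ is $(1,e)$-null for some $e$ with $m\leq e\leq m+o(d)$.

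Put $N=\lceil d/L\rceil$. By Theorem \ref{regthm} and \eqref{outcome},
$$\reg^{r-s+1}F^-_{T_{s-1}}=O\big(L^Bd\,(a_1\cdots a_{s-1})^4\big)\leq Na_s.$$
Apply Lemma \ref{cut} for $s=r-1,\ldots,1$, with $g=g_s$ and $A=T_{s-1}\setminus T_s$. It shows that $u_0$ is $(r,\,e+(r-1)(N-1))$-null. Since $e+(r-1)(N-1)=m+o(d)\leq t$, the map $u_0$ kills $H^r(F^-(t-m))$. So $\Phi$ vanishes on the new tensor, a contradiction.
\end{proof}

\section{The first nonzero $\BK_{p,q}(b;d)$}

For $q\geq1$ and $b\geq0$, put
$$\kappa_{q,b}(d)=\min\{k\ :\ H^q(\W^kM_d(b'))\neq0\mbox{ for some }V\mbox{ and some }b'\geq b\}.$$
This is nondecreasing in $b$. By \eqref{koszul} and Fact 3.i), we have $\kappa_{q,b}(d)\leq h_{q,b}(d)$ for large $d$, and the first theorem of the introduction follows from:

\begin{thm}\label{main}
Fix $q\geq1$ and $b\geq0$. Then $\kappa_{q,b}(d)=h_{q,b}(d)$ for $d\gg0$.
\end{thm}

\subsection{Lowering $d$ along a hyperplane}

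Assume that $\dim V\geq q+2$. Fix a nonzero $\ell\in V$, and put $\overline V=V/\C\ell$ and $H=\P(\overline V)$. With $g=\ell$, the bundle $\overline M_d$ of \S3.1 is the kernel bundle of $H$. Let $P\subset GL(V)$ be the stabilizer of $\C\ell$, and let $\chi$ be its character on this line.

Call a $P$-module \emph{negligible} if it has no nonzero $P$-equivariant map to any $GL(V)$-module. This property passes to quotients, to extensions, and to tensor products with $GL(V)$-modules. Moreover,
\begin{equation}\label{dominant}
\BS_\lambda\overline V\otimes\chi^j\mbox{ is negligible if }\lambda_1>j.
\end{equation}
Indeed, a nonzero map would produce a highest weight vector of the non-dominant weight $(j,\lambda)$.

Suppose that a bundle $\cG$ is a tensor product of a polynomial representation with exterior and symmetric powers of kernel bundles. Replacing each kernel bundle by the corresponding space of forms gives the \emph{ambient space} $G$ of $\cG$, with $\cG\subseteq G\otimes\O$.

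\begin{lem}\label{negligible}
Fix $q\geq1$ and $C>0$, and let $d\gg0$. Let $\cG$ be such a bundle on $H$, made from a polynomial representation of $GL(\overline V)$ and at most $Cd^{q-1}$ kernel bundles of degrees at least $d-2$. Let $E=\W^{k'}M_{d-1}$, where $k'\leq Cd^{q-1}$, and let $t\geq0$. Then the following modules are negligible after any twist by $\chi^j$ with $j\leq Cd^{q-1}$:
\begin{enumerate}[i)]
\item $H^{q-1}(\cG\otimes E|_H(t+d))$.
\item The cokernel of $H^{q-1}(\cG\otimes E|_H(t))\to G\otimes H^{q-1}(E|_H(t))$.
\item The cokernel of $H^{q-1}(\cG\otimes E|_H(t))\to H^{q-1}(\cG(t))\otimes\W^{k'}S^{d-1}V$.
\end{enumerate}
\end{lem}

\begin{proof}
Filter the inclusion $E|_H\subseteq\W^{k'}S^{d-1}V\otimes\O_H$ by the number of factors divisible by $\ell$. The graded pieces are the inclusions $\W^i\overline M_{d-1}\subseteq\W^iS^{d-1}\overline V\otimes\O_H$, tensored with $\W^{k'-i}S^{d-2}V\otimes\chi^{k'-i}$. A complement to $\C\ell$ splits the two filtrations compatibly. So cohomology and cokernels can be computed one graded piece at a time.

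The quotient of a trivial ambient bundle by its product of kernel bundles is filtered by subproducts, each tensored with a polynomial representation and twisted by one of the degrees. Hence, apart from the factor $\W^{k'-i}S^{d-2}V\otimes\chi^{k'-i}$, every constituent of a graded piece occurs in some $U\otimes H^{q-1}(\overline F(t'))$. Here $U$ is a polynomial representation of $GL(\overline V)$, the bundle $\overline F$ is a product on $H$ of length $O(d^{q-1})$ with degrees at least $d-2$, and $t'\geq d-2$.

Such a constituent has $\lambda_1>2Cd^{q-1}$. This follows from Theorem \ref{firstrow} if $q\geq2$, and from Fact 1 if $q=1$. Now apply \eqref{dominant}.
\end{proof}

Let $\cF_a\subseteq\W^kM_d$ be the image of $\W^aM_d\otimes\W^{k-a}(\ell M_{d-1})$. Put
$$\mathcal Q=M_d/\ell M_{d-1}=\ker\big(S^d\overline V\otimes\O_\P\to\O_H(d)\big).$$
Then $\cF_a/\cF_{a-1}=\W^a\mathcal Q\otimes\W^{k-a}M_{d-1}\otimes\chi^{k-a}$, and there is an exact sequence
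\begin{equation}\label{residue}
0\to\W^a\mathcal Q\to\W^aS^d\overline V\otimes\O_\P\to\W^{a-1}\overline M_d(d)\to0.
\end{equation}

\begin{lem}\label{order}
Fix $q\geq1$ and $C>0$, and let $d\gg0$. Let $b\geq0$ be arbitrary, let $k\leq Cd^{q-1}$, and let $W$ be a nonzero quotient of the $GL(V)$-module $H^q(\W^kM_d(b))$. Let $a$ be least such that $H^q(\cF_a(b))\to W$ is nonzero.
\begin{enumerate}[i)]
\item This map factors through a $P$-equivariant map
$$\pi:\W^aS^d\overline V\otimes H^q(\W^{k-a}M_{d-1}(b))\otimes\chi^{k-a}\to W.$$
In particular, $k-a\geq\kappa_{q,b}(d-1)$.
\item If $q\geq2$, then $k\geq\kappa_{q,b+1}(d-1)$ or $a\geq\kappa_{q-1,b+1}(d)$.
\end{enumerate}
\end{lem}

\begin{proof}
i) The bundle $\W^j\mathcal Q$ has a left resolution by the $\W^{j-i}M_d\otimes S^iM_{d-1}$. So $H^{q+1}(\cF_{a-1}(b))=0$ by Theorem \ref{regthm}.ii), and the map descends to $H^q((\cF_a/\cF_{a-1})(b))$. Tensor \eqref{residue} with $\W^{k-a}M_{d-1}(b)\otimes\chi^{k-a}$. The last term has no $H^q$ by Theorem \ref{regthm}.i). Its $H^{q-1}$ is negligible by Lemma \ref{negligible}.i), and therefore maps to zero in $W$.

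ii) We have $\widetilde M_d\subseteq M_d\subseteq\widetilde M_d(H)$, and an exact sequence
$$0\to\ell M_{d-1}\to\widetilde M_d\to S^d\overline V\otimes\O(-H)\to0.$$
Take the image of $\W^a\widetilde M_d\otimes\W^{k-a}(\ell M_{d-1})$ in $\W^k\widetilde M_d$, and let $\cF'$ be its twist by $(a+1)H$. Then $\cF_a\subseteq\cF'$. Also $\cF'$ is an iterated extension of the bundles $\W^{k-j}M_{d-1}(a+1-j)$ with $j\leq a$. If $k<\kappa_{q,b+1}(d-1)$, it follows that $H^q(\cF'(b))=0$. So $H^q(\cF_a(b))$ is a quotient of $H^{q-1}((\cF'/\cF_a)(b))$.

Let $\cP$ be the alternating part of the sheaf \eqref{polar}, for $F_A=M_d^{\otimes k}$, $g=\ell$ and $N=a+1$. The image of $H^q(\cF_a(b))$ in $H^q(\W^kM_d(b))$ then lies in the image of $H^{q-1}(\cP(b))$. So this last group is nonzero. By \eqref{pieces}, some $H^{q-1}(\W^j\overline M_d(b+s))$ with $j\leq a$ and $s\geq1$ is nonzero.
\end{proof}

\subsection{The inductive statement}

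We prove Theorem \ref{main} by induction on $q$, together with a statement about the first nonzero group. Put $k=h_{q,b}(d)$ and $k'=h_{q,b}(d-1)$. Start from $\cB_{0,b}=\O$ and $\mu_{0,b}=\mathrm{id}$, and define
$$\cB_{q,b}=\cB_{q-1,b+1}\otimes S^{k'}V\otimes\W^{k'}M_{d-1},\qquad\mu_{q,b}:\cB_{q,b}\to\W^kM_d,$$
$$\mu_{q,b}(\beta\otimes x^{k'}\otimes f_1\wedge\cdots\wedge f_{k'})=\mu_{q-1,b+1}(\beta)\wedge xf_1\wedge\cdots\wedge xf_{k'}\qquad(x\in V).$$
The exponents match by \eqref{pascal}.

Let $\cC_{q,b}$ be obtained from $\cB_{q,b}$ by replacing the last factor with $S^{q+1}M_{d-2}\otimes\W^{k'-q-1}M_{d-1}$. The composite
$$\W^{q+1}V\otimes S^{q+1}M_{d-2}\subseteq\W^{q+1}(V\otimes M_{d-2})\to\W^{q+1}M_{d-1},$$
followed by the wedge product, defines $\nu_{q,b}:\W^{q+1}V\otimes\cC_{q,b}\to\cB_{q,b}$. Precomposing with the Koszul differential $\W^{q+2}V\otimes\O(-1)\to\W^{q+1}V\otimes\O$ gives
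$$\rho_{q,b}:\W^{q+2}V\otimes\cC_{q,b}(-1)\to\cB_{q,b}.$$

The same formulas define these maps on the ambient trivial bundles. \emph{On ambient spaces, $\nu_{q,b}$ is surjective.} Indeed $k'>\dim S^{d-1}\C^q$, so every constituent of $\W^{k'}S^{d-1}V$ has at least $q+1$ rows. By Fact 1, it lies in the ideal of $(q+1)\times(q+1)$ minors.

The additional statement is:
\begin{enumerate}
\item[$(*_q)$] Fix $b\geq0$, and let $d\gg0$ and $\dim V\geq q+2$. On $H^q(\,\cdot\,(b))$, the map $\mu_{q,b}$ is surjective and the map $\mu_{q,b}\rho_{q,b}$ is zero.
\end{enumerate}

\paragraph{The case $q=1$.} Here $k=k'=b+2$. A product of length $j$ has $\reg^1\leq j$, so $\kappa_{1,b}(d)=b+2$. Lemma \ref{order}.i) then forces $a=0$ for every nonzero quotient $W$. This is the surjectivity in $(*_1)$.

The Koszul differential $\W^3V\otimes\O(-1)\to\W^2V\otimes\O$ has image $\W^2M_1$, and $S^{d-2}V\cdot M_1\subseteq M_{d-1}$. So $\rho_{1,b}$ factors through a sum of copies of $\W^bM_{d-1}(-1)$. Since $H^1(\W^bM_{d-1}(b-1))=0$, this proves $(*_1)$.

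\vskip.3cm
From now on $q\geq2$, and we assume Theorem \ref{main} for $q-1$, together with $(*_{q-1})$.

\subsection{$\kappa_{q,b}(d)$ up to a constant}

Fix $C$, and let $d\gg0$. For every $b\geq0$ with $\kappa_{q,b}(d)\leq Cd^{q-1}$, Lemma \ref{order} gives
\begin{equation}\label{recursion}
\kappa_{q,b}(d)\geq\min\{\kappa_{q,b+1}(d-1),\ \ \kappa_{q,b}(d-1)+\kappa_{q-1,b+1}(d)\}.
\end{equation}
Now fix $b$ and $0<\theta<1$, and iterate \eqref{recursion} from $d$ down to $\lceil\theta d\rceil$. Every value $\kappa_{q,b'}(d')$ that we meet is at most $h_{q,b}(d)$. So one constant $C$, depending on $\theta$, serves for all the steps. By Theorem \ref{regthm}.i), we always have $b'\leq(\log d)^{O(1)}$. Hence the first term of the minimum is used at most $(\log d)^{O(1)}$ times. Every other step contributes at least $\kappa_{q-1,b+1}(d')=h_{q-1,b+1}(d')$. By \eqref{pascal},
$$\kappa_{q,b}(d)\geq h_{q,b}(d)-h_{q,b}(\lceil\theta d\rceil)-o(d^{q-1}).$$
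Letting $\theta\to0$, we find that $\kappa_{q,b}(d)\sim h_{q,b}(d)$ for every fixed $b$.

The leading coefficient of $h_{q,b}$ increases strictly with $b$. So for $d\gg0$, both $\kappa_{q,b+1}(d)$ and $\kappa_{q,b+1}(d-1)$ exceed $h_{q,b}(d)$, and the minimum in \eqref{recursion} is its second term. The nonnegative integer $h_{q,b}(d)-\kappa_{q,b}(d)$ is therefore eventually nonincreasing, and hence eventually constant. In other words,
\begin{equation}\label{tight}
\kappa_{q,b}(d)=\kappa_{q,b}(d-1)+h_{q-1,b+1}(d)\qquad\mbox{for }d\gg0.
\end{equation}

\subsection{The constant is zero}

We need one fact from representation theory. Let $\mathbb F$ be a polynomial functor, and let $\mathbb F_j$ be the part of $\mathbb F(V\oplus\C w)$ of degree $j$ in $w$. Thus $\mathbb F_0=\mathbb F(V)$. A vector $z\in V$ acts by the operator $z\partial_w:\mathbb F_{j+1}\to\mathbb F_j$, and these operators commute.

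\begin{lem}\label{rows}
Suppose that every Schur functor in $\mathbb F$ has at least $q+2$ rows. Consider the elements
\begin{equation}\label{relations}
\sum_{i=0}^q(-1)^i\,z_0\wedge\cdots\widehat{z_i}\cdots\wedge z_q\otimes z_i\eta\ \in\ \W^q\overline V\otimes\mathbb F(V),
\end{equation}
where $z_i\in V$, $\eta\in\mathbb F_1$ and $\ell\eta=0$. Their span contains $\W^q\overline V\otimes\ker(\mathbb F(V)\to\mathbb F(\overline V))$.
\end{lem}

\begin{proof}
We may take $\mathbb F=\BS_\lambda$. Choose a basis of $V$ that contains $\ell$, and identify $\overline V$ with the span of the other basis vectors. Write $E_{xy}=x\partial_y$, and consider the Koszul differential $\partial=\sum_x\iota_x\otimes E_{xw}$.

We first check that $\partial:\W^{q+2}V\otimes\mathbb F_1\to\W^{q+1}V\otimes\mathbb F_0$ is surjective. Its composite with $\sum_y(y\wedge)\otimes E_{wy}$ is
$$\sum_i\lambda_i-\sum_{x,y}E_{yx}\otimes E_{xy}.$$
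A constituent of $\W^{q+1}V\otimes\BS_\lambda V$ is obtained by adding one box to each row in a set $I$ of $q+1$ rows. On it, the second sum acts by the scalar
$$\sum_{i\in I}(\lambda_i+1-i)+\binom{q+1}2\ \leq\ \lambda_1+\cdots+\lambda_{q+1}\ <\ \sum_i\lambda_i.$$
So the composite is invertible.

Now let $\omega\in\W^q\overline V$, and let $v\in\mathbb F_0$ have degree $i\geq1$ in $\ell$. Write
$$\ell\wedge\omega\otimes v=\partial(\ell\wedge\alpha+\beta),\qquad\alpha\in\W^{q+1}\overline V\otimes\mathbb F_1,\quad\beta\in\W^{q+2}\overline V\otimes\mathbb F_1.$$
We may assume that $\beta$ has degree $i+1$ in $\ell$. It then has positive weight for the $\mathfrak{sl}_2$ that acts on $\ell$ and $w$. So $\beta=E_{\ell w}\gamma$ with $\gamma\in\W^{q+2}\overline V\otimes\mathbb F_2$. After subtracting $\partial(\ell\wedge\gamma)$, we may assume that $\beta=0$. Then $E_{\ell w}\alpha=0$ and $\partial\alpha=-\omega\otimes v$.
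\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and of $(*_q)$]
Let $d\gg0$. Put $k=\kappa_{q,b}(d)$, $k'=\kappa_{q,b}(d-1)$ and $a=k-k'$. By \eqref{tight}, $a=h_{q-1,b+1}(d)=\kappa_{q-1,b+1}(d)$. Write
$$E=\W^{k'}M_{d-1},\quad\cH=H^q(\W^kM_d(b)),\quad\cH'=H^q(E(b)),\quad\cA=\W^a\overline M_d,\quad A=\W^aS^d\overline V.$$
Let $\cB,\cC,\mu,\nu,\rho$ be the objects of \S5.2 on $H$, for the pair $(q-1,b+1)$. In this proof, $B$ and $C$ denote the ambient spaces of $\cB$ and $\cC$. We omit powers of $\chi$, whose exponents are all at most $k'$.

Take any $V$ with $\dim V\geq q+2$ and $\cH\neq0$. Such a $V$ exists, since $\kappa_{q,b+1}(d)>k$. For every nonzero quotient of $\cH$, the two parts of Lemma \ref{order} show that the integer defined there equals $a$. So we have a map
$$\pi:A\otimes\cH'\to\cH$$
whose image generates $\cH$ as a $GL(V)$-module.

\paragraph{Restriction to $H$.} Let $\partial$ denote the connecting maps for restriction to $H$. The map $\partial:H^{q-1}(E|_H(b+1))\to\cH'$ is surjective, because $\kappa_{q,b+1}(d-1)>k'$. Put
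$$\phi=\pi\circ(1\otimes\partial):A\otimes H^{q-1}(E|_H(b+1))\to\cH.$$
Next consider the subbundle of $\W^kM_d|_H$ spanned by the wedges with at least $k'$ factors in $\ell S^{d-1}V$. It splits as a sum of bundles $\W^j\overline M_d$ with $j\leq a$. Those with $j<a$ have no $H^{q-1}$ in the twist $b+1$. So on this subbundle, $\partial$ is a map
$$\psi:H^{q-1}(\cA(b+1))\otimes\W^{k'}S^{d-1}V\to\cH.$$
We claim that
\begin{equation}\label{match}
\phi\mbox{ and }\psi\mbox{ have the same pullback to }H^{q-1}(\cA\otimes E|_H(b+1)).
\end{equation}
Indeed, $\W^aM_d\otimes E$ maps both to $\W^kM_d$ and to $A\otimes E$. By the definition of $\pi$, the two resulting maps from $H^q(\W^aM_d\otimes E(b))$ to $\cH$ agree. Now restrict to $H$, use the naturality of $\partial$, and note that $\W^aM_d|_H\to\cA$ is a split surjection.

\paragraph{The subspace $\pi(\mu(B)\otimes\cH')$ generates $\cH$.} Work in the quotient of $\cH$ by the $GL(V)$-module that this subspace generates. There $\phi\circ\mu=0$. By \eqref{match}, the map $\psi\circ\mu$ vanishes on the image of $H^{q-1}(\cB\otimes E|_H(b+1))$. So $\psi\circ\mu=0$ by Lemma \ref{negligible}.iii), and then $\psi=0$ by $(*_{q-1})$. By \eqref{match} and Lemma \ref{negligible}.ii), we get $\phi=0$. Hence $\pi=0$, and the quotient is zero.

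\paragraph{Constituents with many rows do not contribute.} View $\cH'$ as the value on $V$ of the functor $\mathbb F=\BK_{k'-q,q}(b;d-1)$. Let $\mathbb F''\subseteq\mathbb F$ be the sum of the Schur functors with at least $q+2$ rows, and put $\cH''=\mathbb F''(V)$. We claim that
\begin{equation}\label{kill}
\pi(\mu(B)\otimes\cH'')=0.
\end{equation}

Consider the map $\phi\circ\mu\rho$ on $\W^{q+1}\overline V\otimes C\otimes H^{q-1}(E|_H(b))$. By \eqref{match} and $(*_{q-1})$, it vanishes on the image of $H^{q-1}(\W^{q+1}\overline V\otimes\cC\otimes E|_H(b))$. So it is zero by Lemma \ref{negligible}.ii). The image of $H^{q-1}(E|_H(b))$ in $\cH'_-=H^q(E(b-1))$ is the kernel of multiplication by $\ell$. Therefore, for each $c\in C$, the map
$$\pi_c:\W^q\overline V\otimes\cH'\to\cH,\qquad\omega\otimes v\mapsto\pi(\mu\nu(\omega\otimes c)\otimes v),$$
kills the elements \eqref{relations} for which $\eta\in\cH'_-$ and $\ell\eta=0$.

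To compare with Lemma \ref{rows}, consider the Koszul complex that computes $\mathbb F(V\oplus\C w)$, and take its part of degree one in $w$. The terms in which $w$ occurs in the symmetric factor form a subcomplex, with cohomology $w\cH'_-$. The quotient complex has cohomology
$$wS^{d-2}V\otimes H^q(\W^{k'-1}M_{d-1}(b)),$$
which is zero by the minimality of $k'$. So $\eta\mapsto w\eta$ maps $\cH'_-$ onto $\mathbb F_1$. Also $z\partial_w(w\eta)=z\eta$. Hence $\pi_c$ kills all the elements \eqref{relations} of Lemma \ref{rows}, applied to $\mathbb F''$.

Since $\nu$ is surjective on ambient spaces, it follows that $\pi\circ(\mu\otimes1)$ on $B\otimes\cH''$ factors through $B\otimes\mathbb F''(\overline V)\otimes\chi^{k'}$. By Theorem \ref{firstrow} and Fact 2, every $\BS_\lambda$ in $\mathbb F$ has $\lambda_1>k'$. So this module is negligible by Fact 1 and \eqref{dominant}. This proves \eqref{kill}.

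\paragraph{Conclusion.} Since $\cH\neq0$, the last two steps show that $\cH'\neq\cH''$. So $\mathbb F(\C^{q+1})\neq0$, and Fact 3.ii) gives $k'\geq h_{q,b}(d-1)$. Hence $k'=h_{q,b}(d-1)$ and $k=h_{q,b}(d)$. This proves Theorem \ref{main}.

It remains to prove $(*_q)$, which is trivial if $\cH=0$. On $\cB_{q-1,b+1}\otimes\ell^{k'}\otimes E$, the map $\mu_{q,b}$ induces the composite
$$H^q(\cB_{q-1,b+1}\otimes E(b))\longrightarrow B\otimes\cH'\xrightarrow{\ \pi\circ(\mu\otimes1)\ }\cH.$$
The first arrow is surjective. Indeed, the quotient of the ambient bundle by $\cB_{q-1,b+1}$ is a summand of an extension of products twisted by $d-1$. After tensoring with $E(b)$, these have no $H^q$ by Theorem \ref{regthm}.i). So the image of $\mu_{q,b}$ contains $\pi(\mu(B)\otimes\cH')$, and therefore equals $\cH$.

Classes coming from $\rho_{q,b}$ are sent by the first arrow into $B\otimes I$. Here $I\subseteq\cH'$ is an equivariant image of the tensor product of $\W^{q+2}V$ with a polynomial representation. So $I\subseteq\cH''$, and these classes die by \eqref{kill}. Since $\ell$ was arbitrary and the powers $\ell^{k'}$ span $S^{k'}V$, the map $\mu_{q,b}\rho_{q,b}$ is zero on $H^q$.
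\end{proof}

\subsection{Consequences}

\begin{cor}\label{consequences}
Fix $q\geq1$ and $b\geq0$. For all $d$ larger than a constant that depends only on $q$ and $b$, the following hold.
\begin{enumerate}[i)]
\item Let $N=(p+q)d+b$. Let $\mathsf M_d(N)$ be the simplicial complex whose faces are the collections of pairwise disjoint $d$-subsets of $\{1,\ldots,N\}$. Then $\widetilde H_{p-1}(\mathsf M_d(N);\mathbb Q)\neq0$ if and only if $p\geq h_{q,b}(d)-q$.
\item Let $X$ be any complex projective scheme, with $\O_X(1)$ very ample. Let $\cG$ be a coherent sheaf on $X$ such that $\cG(-b)$ is $0$-regular. Then $K_{p,q}(X,\cG;\O_X(d))=0$ for $p<h_{q,b}(d)-q$.
\end{enumerate}
\end{cor}

\begin{proof}
i) The part of weight $(1^N)$ of the Koszul complex for $V=\C^N$ is the augmented chain complex of $\mathsf M_d(N)$ (see \cite{KRW}). Every Schur functor of degree $N$ has a nonzero space of this weight.

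ii) Embed $X$ in $\P$ by $\O_X(1)$, and let $j<h_{q,b}(d)$. By Theorems \ref{main} and \ref{regthm}.ii), we have $\reg^q\W^jM_d\leq b+q$. Hence $H^q(\W^jM_d\otimes\cG)=0$ by \eqref{twist}. The kernel bundle $M$ of the complete linear series of $\O_X(d)$ is an extension of a trivial bundle by a summand of $M_d|_X$. So $H^q(\W^{p+q}M\otimes\cG)=0$. This group is $K_{p,q}(X,\cG;\O_X(d))$, because the sheaves $\cG(id)$ with $i\geq0$ have no higher cohomology.
\end{proof}

\begin{rmk}
The conjecture of \cite{EL} and \cite{EEL} predicts the same formula for all $d\geq b+q+1$. Our argument needs the first rows in Lemma \ref{negligible}, of size about $d^q$, to be much longer than the number of wedge factors. This fails when $b$ is comparable to $d$. We also do not know whether every Schur functor in the first nonzero $\BK_{p,q}(b;d)$ has at most $q+1$ rows.
\end{rmk}

\begin{thebibliography}{MPX}
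\bibitem[Aw]{Aw} B. Awerbuch, \textit{Complexity of network synchronization}, J. ACM \textbf{32} (1985), 804--823
\bibitem[Ba]{Ba} S. Banach, \textit{\"Uber homogene Polynome in $(L^2)$}, Studia Math. \textbf{7} (1938), 36--44
\bibitem[BCR]{BCR} W. Bruns, A. Conca, T. R\"omer, \textit{Koszul homology and syzygies of Veronese subalgebras}, Math. Ann. \textbf{351} (2011), 761--779
\bibitem[DEP]{DEP} C. De Concini, D. Eisenbud, C. Procesi, \textit{Young diagrams and determinantal varieties}, Invent. Math. \textbf{56} (1980), 129--165
\bibitem[Di]{Di} S. Dineen, \textit{Complex analysis on infinite dimensional spaces}, Springer, London (1999)
\bibitem[EEL]{EEL} L. Ein, D. Erman, R. Lazarsfeld, \textit{A quick proof of nonvanishing for asymptotic syzygies}, Algebr. Geom. \textbf{3} (2016), 211--222; arXiv:1501.01612
\bibitem[EL]{EL} L. Ein, R. Lazarsfeld, \textit{Asymptotic syzygies of algebraic varieties}, Invent. Math. \textbf{190} (2012), 603--646
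\bibitem[ES]{ES} D. Eisenbud, F.-O. Schreyer, \textit{The banks of the cohomology river}, Kyoto J. Math. \textbf{53} (2013), 131--144
\bibitem[FZ]{FZ} M. Fulger, X. Zhou, \textit{Asymptotic Schur decomposition of Veronese syzygy functors}, arXiv:1209.4007
\bibitem[G1]{G1} M. Green, \textit{Koszul cohomology and the geometry of projective varieties}, J. Diff. Geom. \textbf{19} (1984), 125--171
\bibitem[G2]{G2} M. Green, \textit{Koszul cohomology and the geometry of projective varieties, II}, J. Diff. Geom. \textbf{20} (1984), 279--289
\bibitem[G3]{G3} M. Green, \textit{Restrictions of linear series to hyperplanes, and some results of Macaulay and Gotzmann}, Lecture Notes in Math. \textbf{1389} (1989), 76--86
\bibitem[HSS]{HSS} B. Haeupler, B. Saha, A. Srinivasan, \textit{New constructive aspects of the Lov\'asz local lemma}, J. ACM \textbf{58} (2011), Art. 28
\bibitem[JPW]{JPW} T. J\'ozefiak, P. Pragacz, J. Weyman, \textit{Resolutions of determinantal varieties and tensor complexes associated with symmetric and antisymmetric matrices}, Ast\'erisque \textbf{87--88} (1981), 109--189
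\bibitem[KRW]{KRW} D. Karaguezian, V. Reiner, M. Wachs, \textit{Matching complexes, bounded degree graph complexes, and weight spaces of $GL_n$-complexes}, J. Algebra \textbf{239} (2001), 77--92
\bibitem[Ke]{Ke} M. Kemeny, \textit{Linear syzygies of projective space}, arXiv:2311.03625
\bibitem[MPX]{MPX} G. Miller, R. Peng, S. C. Xu, \textit{Parallel graph decompositions using random shifts}, Proceedings of SPAA (2013), 196--203
\bibitem[OP]{OP} G. Ottaviani, R. Paoletti, \textit{Syzygies of Veronese embeddings}, Compos. Math. \textbf{125} (2001), 31--37
\bibitem[P]{P} J. Park, \textit{Asymptotic vanishing of syzygies of algebraic varieties}, Comm. Amer. Math. Soc. \textbf{2} (2022), 133--148
\bibitem[V1]{V1} T. Vu, \textit{$N_6$ property for third Veronese embeddings}, arXiv:1303.5532
\bibitem[V2]{V2} T. Vu, \textit{Fourth Veronese embeddings of projective spaces}, arXiv:2612.47758
\end{thebibliography}
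\end{document}
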